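\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\A{\mathcal{A}}
\def\Q{\mathcal{Q}}
\def\N{\mathcal{N}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\supp{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Blow-up for the generalized Benjamin-Ono equation]{Finite time blow-up for the generalized Benjamin-Ono equation with high nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large integer $k$, we prove that the focusing generalized Benjamin-Ono equation $\partial_tu+\mathcal H\partial_x^2u-u^k\partial_xu=0$ has solutions with smooth, compactly supported initial data which blow up in finite time. The blow-up is self-similar, with a smooth positive profile. We construct the profile by a degree argument for the limiting equation $k=\infty$, whose nonlinearity is exponential.
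\end{abstract}

\maketitle

\section{Introduction and statement of the results}
\subsection{Introduction}

This paper is concerned with the lifespan of real solutions of
\begin{equation}\tag{gBO}\label{gBO}
\partial_tu+\H\partial_x^2u\pm u^k\partial_xu=0,\qquad u(0,x)=u_0(x),\qquad x\in\R .
\end{equation}
Here $k$ is a positive integer and $\H$ is the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. We write $D=\H\partial_x=|\partial_x|$. The scaling of the equation preserves the norm of $\dot H^{s_k}(\R)$, where $s_k=1/2-1/k$.

For high powers the local theory is complete. Molinet and Ribaud \cite{MR} treated large data in $H^{1/2}(\R)$. Vento reached $H^s(\R)$ for all $s>s_k$ when $k\ge12$ \cite{V1}, and then the critical space for $k\geq4$ \cite{V2}.

It remains to decide whether these solutions are global. If $k\ge4$ is even and the sign is $+$, the energy is coercive, and Kim and Kwon \cite{KK} proved that all solutions in $H^{1/2}(\R)$ scatter. In the other cases, multiplying $u$ by a constant reduces \eqref{gBO} to the focusing equation
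\begin{equation}\label{foc}
\partial_tu+\partial_x(Du-u^{k+1})=0 .
\end{equation}
Its solutions are global below the ground state \cite{FLP}. Above it, finite time blow-up was observed numerically by Bona and Kalisch \cite{BK} and by Roudenko, Wang and Yang \cite{RWY}.

The closest rigorous result is due to Martel and Pilod \cite{MP}, who constructed a minimal mass blow-up solution in the $L^2$-critical case $k=2$. See also \cite{KMR} for critical equations with stronger dispersion. To our knowledge, no blow-up solution was known for any $k\ge3$. No virial argument is available for \eqref{foc}. For the generalized KdV equation, Koch \cite{Ko} and Lan \cite{La} obtained self-similar blow-up for real powers slightly above the critical one. Their profiles solve an ordinary differential equation and bifurcate from the soliton. For \eqref{foc} the profile equation is nonlocal, and an integer $k\ge3$ is not close to the critical power.

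\subsection{Main results}

\begin{theorem}\label{thblow}
There is $k_0$ such that the following holds for every integer $k\ge k_0$. Let $U$ be given by Theorem \ref{thprof} and let $s_k<s_0<1/2$. There exist $u_0\in\mathcal C_0^\infty(\R)$ and $T,\eta>0$ such that the solution $u\in\mathcal C([0,T);H^\infty(\R))$ of \eqref{foc} with data $u_0$ satisfies
\[
u(t,x)=\lambda^{-1/k}\Big(U\Big(\frac x\lambda\Big)+\eps\Big(t,\frac x\lambda\Big)\Big),\qquad
\|\eps(t)\|_{\dot H^{s_0}\cap\dot H^3}\lesssim\lambda^\eta ,
\]
where $\lambda=\sqrt{2(T-t)}$. In particular $u$ blows up at time $T$, with
\[
\|u(t)\|_{L^\infty}\simeq(T-t)^{-\frac1{2k}},\qquad \|u(t)\|_{\dot H^s}\simeq(T-t)^{-\frac{s-s_k}2}\quad(s_0\le s\le3).
\]
\end{theorem}

Thus, for $k\ge k_0$, all smooth solutions of \eqref{gBO} are global if and only if $k$ is even and the sign is $+$. The main step is the construction of the profile.

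\begin{theorem}\label{thprof}
For every sufficiently large integer $k$, the equation
\begin{equation}\label{prof}
(DU)'+yU'+\frac1kU=(U^{k+1})'
\end{equation}
has a solution $U>0$ such that $U'\in H^\infty(\R)$, $U\in\dot H^s(\R)$ for all $s>s_k$, and $|y|^{1/k}U(y)$ has positive limits as $y\to\pm\infty$.
\end{theorem}

The constant $k_0$ comes from a compactness argument and is not explicit. The powers $3\le k<k_0$ remain open, and we claim neither uniqueness nor stability of $U$.

Let us describe the method. With $\alpha=1/k$ and $U=\alpha^\alpha(1+\alpha V)$, equation \eqref{prof} tends as $k\to\infty$ to
\begin{equation}\label{limit}
(D+y)V'+1=(e^V)' .
\end{equation}
This equation has no small parameter, and its linear part is oscillatory for $y<0$. However, it satisfies an exact flux identity in which every term has a sign (Lemma \ref{flux}). We cut off the nonlinearity for $y>L$ and let $L$ run from $0$ to $\infty$. Compactness is lost in only one way: a single bubble forms at $y=L$, for values of $L$ determined by a Fresnel integral. The Leray-Schauder degree is $0$ for small $L$, and it jumps by $\pm1$ across these values. A nonzero degree persists for large finite $k$.

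Several ingredients have precedents. The passage from a large power to an exponential is classical for elliptic equations \cite{RW}. Our concentration analysis follows Brezis and Merle \cite{BM}; see \cite{DMR} for the nonlocal Liouville equation and \cite{CL} for degree jumps in mean field equations. The kernel in \eqref{Kpsi} was used by Kenig and Martel \cite{KM}. The deduction of Theorem \ref{thblow} from Theorem \ref{thprof} follows the finite codimension scheme of \cite{MRRS}, with a corrected energy as in \cite{Kw}.

Section 2 treats the linear problem, and Section 3 contains the a priori estimates. Theorems \ref{thprof} and \ref{thblow} are proved in Sections 4 and 5 respectively.

\subsection{Notations}
We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. We set $\hat f(\xi)=\int e^{-iy\xi}f\,dy$, $\jb y=(1+y^2)^{1/2}$, $s_\pm=\max(\pm s,0)$ and $\|f\|_{[x]}=\|f\|_{L^2(x,x+1)}$. When working with sequences, we drop the index and pass to subsequences without comment.

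For a compactly supported measure $\mu$, let $P_\mu=-\frac1\pi\log|\cdot|*\mu$, so that $DP_\mu=\mu$. We use freely the interior elliptic regularity of $D$. We also use the Brezis-Merle bound, which follows from Jensen's inequality: if $\mu\ge0$ has small mass, then $e^{P_\mu}$ is bounded in $L^2_{loc}$.

\section{Linear estimates and technical lemmas}
\subsection{Linear estimates}

Let $0\le\alpha\le1/8$. Given a real $f\in L^2$, we consider the system
\begin{equation}\label{lin}
(D+y)W+Z=f',\qquad Z'=\alpha W,\qquad W\in L^2 .
\end{equation}
We shall need the entire functions
\[
\A(z)=\int_0^\infty e^{-i\eta^2/2-iz\eta}\,d\eta,\qquad\gamma(z)=-\A'(z)=1-iz\A(z).
\]

\begin{lemma}\label{solv}
System \eqref{lin} has at most one solution $W[f]$, $Z[f]$. A solution exists in each of the following cases.
\begin{enumerate}[(a)]
\item $\supp f\subset[-r,r]$. The map $f\mapsto(W,Z(0))$ is then bounded from $L^2(-r,r)$ to $L^2\times\R$ and continuous in $\alpha$. Moreover $W$ is of class $H^\infty$ outside any neighborhood of $\supp f$.
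\item $f\in H^\infty$. Then $W\in H^\infty$.
\item $\alpha=0$, and $f$ is supported in $[0,\infty)$ and has bounded variation. Then $\|W\|_{L^2}\lesssim\|f'\|_{\mathcal M}$, the total variation of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\xi>0$, the function $g=\hat W$ must solve
\begin{equation}\label{ode}
g'=(i\xi+\alpha/\xi)g+\xi\hat f .
\end{equation}
The homogeneous solution $\xi^\alpha e^{i\xi^2/2}$ is not in $L^2$, whence uniqueness. Conversely, an $L^2$ solution of \eqref{ode} is $O(\xi^\alpha)$ at $0$ and yields a solution of \eqref{lin}. If $\alpha>0$, then $Z$ is the primitive of $\alpha W$ vanishing at infinity, and $Z(0)=\frac\alpha\pi\im\int_0^\infty g\,d\xi/\xi$. If $\alpha=0$, then $Z=\frac1\pi\im g(0)$.

In case (b) we take
\begin{equation}\label{gform}
g(\xi)=-\xi^\alpha e^{i\xi^2/2}\int_\xi^\infty\eta^{1-\alpha}e^{-i\eta^2/2}\hat f(\eta)\,d\eta .
\end{equation}
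In case (a) we integrate along $\eta=\xi+e^{-i\pi/4}t$, $t>0$. This gives $g=\int f(z)e^{-iz\xi}(i+\mathsf r_\alpha(z,\xi))dz$, where $\mathsf r_\alpha$ is continuous in $(\alpha,z,\xi)$ and is a symbol of order $-1$ for $\xi\geq1$. The assertions follow. For $\alpha=0$ this formula reads
\begin{equation}\label{gker}
g(\xi)=\int f(z)e^{-iz\xi}\big(i+z\A(z+\xi)\big)dz=i\int e^{-iz\xi}\A(z+\xi)\,df(z).
\end{equation}
The last expression proves (c), since $\A\in L^2(0,\infty)$.
\end{proof}

We set $\Theta[f]=f-\H W$, so that
\begin{equation}\label{Theta}
\Theta'=yW+Z .
\end{equation}
In the rest of this section $\alpha=0$. We define $\Gamma[f]$ and the real numbers $\beta[f]$, $J[f]$ by
\[
\Gamma=-ig(0)=\pi\beta-iJ .
\]
Thus $Z=\beta$, and $\Gamma=\int f\gamma$ in cases (a) and (c). Formulas proved in case (a) extend to case (c) by truncation. For $z>0$ and $d=z-y>0$, let
\[
\kappa(y,z)=\frac z\pi\int_0^\infty\omega e^{-d\omega}\re\A(z-i\omega)\,d\omega .
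\]

\begin{lemma}\label{fresnel}
In the quadrant $\re z\ge0\ge\im z$ we have $\re\gamma>0$, $\re\A>0$, and
\[
\A(z)=-iz^{-1}+O(|z|^{-3}),\qquad\gamma(z)=-iz^{-2}+O(|z|^{-4}).
\]
On $[0,\infty)$ we have $\im\gamma=-z\re\A\le0$ and $\int_0^\infty\re\A=\pi/4$. Moreover,
\begin{equation}\label{kappa}
0<\kappa(y,z)\lesssim\frac{z}{(1+\jb zd)^2}\Big(\frac1d+\frac1{\jb z}\Big),\qquad d\,\kappa(y,z)\gtrsim z\quad\text{if }\jb zd\le4,
\end{equation}
and $\kappa+|\partial_y\kappa|\lesssim z^{-4}$ for $z\ge1$, $y\le z/2$.
\end{lemma}

\begin{proof}
The expansions follow by integration by parts. For $s>0$, a rotation of the contour gives
\[
\re\gamma(s)=\re\gamma(-is)=\int_0^\infty e^{-s\sqrt{2t}}\sin t\,dt>0 .
\]
Hence $\re\gamma>0$ in the quadrant by the maximum principle. It follows that $\re\A(z)=\int_0^\infty\re\gamma(z+s)ds>0$. Next, $\int_0^\infty\re\A=\frac\pi2-\int_0^\infty\sin(\eta^2/2)\frac{d\eta}\eta=\frac\pi4$. The bounds on $\kappa$ come from $\re\A(z-i\omega)=\frac\omega{z^2+\omega^2}+O(|z-i\omega|^{-3})$.
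\end{proof}

We call $f$ \emph{regular} if it is the sum of a function of type (a) and a function of type (b).

\begin{lemma}\label{quad}
\begin{enumerate}[(i)]
\item If $f$ is regular, then $\Theta\in H^1$ and
\begin{equation}\label{rank}
\int f\,\Theta'=\frac{|\Gamma|^2}{2\pi}.
\end{equation}
\item If $\supp f\subset[0,\infty)$ and $y$ lies to the left of $\supp f$, then
\[
\Theta'(y)=\int\kappa(y,z)f(z)\,dz .
\]
\item If $f$ is regular and $y>0$ lies to the right of $\supp f$, then
\[
\Theta'(y)=\frac1\pi\re\big(\gamma(y)\overline\Gamma\big)-\int\kappa(z,y)f(z)\,dz .
\]
\item The kernel of $f\mapsto W$ is $-\frac1{\pi(y-z)}$ plus a locally bounded function.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi>0$ we have $\hat\Theta=\hat f+ig=g'/\xi$. By \eqref{gker}, the contribution of a source at $z$ to $\hat\Theta$ is $ize^{-iz\xi}\A(z+\xi)$. This shows that $\Theta\in H^1$, and rotating the contour to $\xi=-i\omega$ gives (ii). By Plancherel's formula,
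\[
\int f\Theta'=\frac1\pi\re\int_0^\infty ig'\,\overline{(g'/\xi-ig)}\,d\xi=-\frac1\pi\re\int_0^\infty g'\bar g\,d\xi=\frac{|g(0)|^2}{2\pi}.
\]
Polarizing \eqref{rank} and using (ii), we get (iii). Finally, (iv) follows from \eqref{gker}, because $z\A(z+\xi)=-iz/(1+\xi)+O(\jb\xi^{-2})$ and $\int_0^\infty\frac{\sin t\xi}{1+\xi}d\xi$ is bounded in $t$.
\end{proof}

\begin{lemma}\label{smooth}
Let $\zeta_0$ be smooth, supported in $(0,\infty)$, and equal to $y^{-1}$ or to $y^{-3/4}$ for large $y$. For $r\ge1$, the function $\zeta=r^{-1}\zeta_0(y/r)$ satisfies
\[
|\Gamma[\zeta]|\lesssim r^{-2},\qquad|\Theta[\zeta]'-\zeta'|\lesssim r^{-2}(r+|y|)^{-2}.
\]
\end{lemma}

\begin{proof}
By \eqref{gform}, $|g|\lesssim r^{-2}\jb{r\xi}^{-10}$. Then \eqref{ode} gives $\|(\xi g)''\|_{L^1}\lesssim r^{-2}$. Now $\zeta'-\Theta'=DW=\frac1\pi\re\int_0^\infty e^{iy\xi}\xi g\,d\xi$. We estimate this integral directly, and also after two integrations by parts.
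\end{proof}

\subsection{Technical lemmas}

Let $V[f]$ be the primitive of $W[f]$ for which
\[
q[f]:=-V[f]-\beta\log|y|
\]
tends to $0$ at $-\infty$. Then $q(+\infty)=-J$, and
\begin{equation}\label{qeq}
q'=-\Theta'/y,\qquad Dq=\Theta-f+\pi\beta\delta_0,\qquad(D+y)\Theta=yf-J/\pi .
\end{equation}
For regular $f$, the function $I=\Theta+yq$ satisfies $I'=q$ and
\begin{equation}\label{Ieq}
I(y)=|y|\int_{-\infty}^y\frac{\Theta}{z^2}\,dz\quad(y<0),\qquad I(y)=y\Big(\int_y^\infty\frac\Theta{z^2}\,dz-J\Big)\quad(y>0).
\end{equation}
If $f\ge0$ is supported in $[0,\infty)$, Lemmas \ref{fresnel} and \ref{quad} give, for each $\epsilon>0$,
\begin{equation}\label{qplus}
0\le q(y),\ q'(y)\lesssim_\epsilon y^{-2}\int f\jb z^{-2}dz\qquad(y\le-\epsilon).
\end{equation}
If moreover $\supp f\subset[2r,\infty)$ with $r\ge1/2$, they give
\begin{equation}\label{farV}
\|W\|_{L^\infty(-\infty,r)}+\|V\|_{L^\infty(-r,r)}\lesssim_r\int fz^{-3}dz .
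\end{equation}

For a weight $\psi$, we set $\Q_\psi(q)=\frac1{2\pi}\iint K_\psi(y,z)q(y)q(z)\,dydz$, where
\begin{equation}\label{Kpsi}
K_\psi=\frac{\psi'(y)+\psi'(z)-2\frac{\psi(y)-\psi(z)}{y-z}}{(y-z)^2}=\int_0^1s(1-s)\psi'''(sy+(1-s)z)\,ds .
\end{equation}

\begin{lemma}\label{weight}
Let $f$ be regular. Let $\varphi$ be smooth except for a possible corner at $0$, constant near $-\infty$ and zero near $+\infty$, with $\varphi(0)=0$. Then
\begin{equation}\label{w1}
\int\varphi f\Theta'=-\frac12\int\varphi'\Theta^2+\Q_{y\varphi}(q).
\end{equation}
If $\psi\in\mathcal C^{1,1}$ has compact support, then
\begin{equation}\label{w2}
\int\psi fW=\int\Big(-\psi'\Theta V+\frac12(y\psi)'V^2-\beta\psi V\Big)+\Q_\psi(V).
\end{equation}
\end{lemma}

\begin{proof}
By the antisymmetry of $\H$ and two integrations by parts,
\[
\int\psi q'Dq=\frac1{2\pi}\iint\frac{\psi(y)-\psi(z)}{y-z}q'(y)q'(z)\,dydz=\Q_\psi(q).
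\]
There is no boundary term, since $q(-\infty)=0$ and $\psi=0$ near $+\infty$. For \eqref{w1}, take $\psi=y\varphi$ and insert $f=\Theta-Dq+\pi\beta\delta_0$ and $\Theta'=-yq'$. For \eqref{w2}, insert $f=\Theta+DV$, integrate $\psi V'\Theta$ by parts and use \eqref{Theta}.
\end{proof}

\begin{lemma}\label{ell}
Let $x\ge4$ and $E=(x-2,x+3)$. Suppose that $(D+y)Y=f'+G$ on $E$, and let $B=\|G\|_{L^2(E)}+\sup_{x'}\|Y\|_{[x']}$. Then
\[
\|Y\|_{[x]}\lesssim\|f\|_{L^2(E)}+B/x .
\]
If $f=0$, then also $\|Y\|_{L^\infty(x,x+1)}\lesssim Bx^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff supported in $E$. Then $\|[D,\chi]Y\|_{L^2}\lesssim B$, so that $(D+x)(\chi Y)-(\chi f)'$ has $L^2$ norm $O(B+\|f\|_{L^2(E)})$. It suffices to invert the multiplier $|\xi|+x$.
\end{proof}

\section{Nonlinear estimates}
\subsection{The auxiliary problems}

Fix a smooth $\chi_0\ge0$ with $\chi_0=0$ on $(-\infty,-1]$ and $\chi_0=1$ on $[-1/2,\infty)$. The parameters are $\alpha\in[0,1/8]$, $\beta\ge1$, $\tau\in[0,1]$, a large $\ell\le\infty$, and $L\in[0,\ell]$. We take $\beta=\tau=1$ when $\alpha>0$. Let
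\[
h(y)=|y|^{\beta-1}\big(\tau\one_{y<0}+\one_{0<y<L}\big),\qquad F_\alpha(V)=(1+\alpha V)^{1+1/\alpha},\qquad F_0(V)=e^V .
\]
We consider the problem
\begin{equation}\label{P}
(D+y)W+\beta+\alpha V=f',\qquad f=\chi_0(y/\ell)\,h\,F_\alpha(V),\qquad W=V'\in L^2 .
\end{equation}
Thus $W=W[f]$ and $Z[f]=\beta+\alpha V$. We measure $V$ by
\[
\Phi=\alpha^{-1}\log(1+\alpha V)+\log\jb y\quad(\alpha>0),\qquad\Phi=V+\beta\log\jb y\quad(\alpha=0).
\]
A \emph{solution} is required to have $\Phi\in L^\infty(-\ell,\ell)$ and $W\in H^\infty(-\infty,-1)$. For finite $\ell$, the second condition follows from elliptic regularity and Lemma \ref{solv}.

\begin{lemma}\label{reg}
Let $V$ be a solution with $\beta$, $|Z|$ and $\sup_x\|W\|_{[x]}$ at most $M$. Assume that $\Phi\le M$ on $\supp f$, and also that $\Phi\ge-M$ there if $\alpha>0$. Then
\[
\|W\|_{[x]}\le C/x\quad(x\ge4),\qquad\|W\|_{H^m(-\infty,-1)}\le C_m ,
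\]
provided that $(m+2)\alpha\le1$ or $1/\alpha$ is an integer. The constants depend only on $M$ and $m$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{ell}. For $y\le-1$, write $f=\omega(y)F_\alpha(V)$. Then
\[
|\omega^{(i)}F_\alpha^{(j)}(V)|\lesssim|y|^{-1-i+(j-1)\alpha}.
\]
Under our restriction on $m$, all coefficients of this form which occur below are bounded. Elliptic regularity bounds all derivatives of $W$ on compact subsets of $(-\infty,0)$. It also gives $\|W'\|_{[x]}\lesssim|x|$, and hence $|W|\lesssim|y|^{1/2}$.

Let $Y=\chi W$, where $\chi=1$ for $y\le-r-1$ and $\chi=0$ for $y\ge-r$. The commutator $[D,\chi]W$ is bounded in every Sobolev space. Multiply \eqref{P} by $\chi$, differentiate $m+1$ times and integrate against $Y^{(m)}$. Since $\partial_yD$ is antisymmetric, we obtain
\[
\Big(m+\frac12+\alpha\Big)\|Y^{(m)}\|_{L^2}^2\le\Big|\int(\chi f')^{(m+1)}Y^{(m)}\Big|+C_r\|Y^{(m)}\|_{L^2}.
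\]
Here $\chi f'=bY+\chi\omega'F_\alpha(V)$, with $b=\omega F_\alpha'(V)$ and $|b'|\lesssim|y|^{\alpha-1/2}$. We argue by induction on $m$, taking $r$ large at each step.

After one integration by parts, the terms quadratic in $Y^{(m)}$ have coefficients $O(r^{\alpha-1/2})$, and they are absorbed. This settles the case $m=0$. For $m=1$, the only other term which is not $O(\|Y'\|_{L^2}+1)$ is bounded by
\[
\int|y|^{2\alpha-1}|Y|^3|Y'|\lesssim r^{2\alpha-1}\|Y\|_{L^2}^2\|Y'\|_{L^2}^2 ,
\]
and it is absorbed too. For $m\ge2$, the remaining terms are $O(1+\|Y^{(m)}\|_{L^2}^{3/2})$, by the induction hypothesis and the Gagliardo-Nirenberg inequality.
\end{proof}

\begin{lemma}\label{comp}
Let $V_n$ be solutions with $\ell_n\to\infty$ and $\beta_n$ bounded, such that either $\alpha_n\to0$ or $\alpha_n=1/k$ for a fixed integer $k$. Suppose that $\|\Phi_n\|_{L^\infty(-\ell_n,\ell_n)}+\|W_n\|_{L^2}$ is bounded. Then a subsequence converges to a solution with $\ell=\infty$, in the sense that
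\[
\|\Phi_n-\Phi\|_{L^\infty(-\ell_n,\ell_n)}+\|W_n-W\|_{L^2}\to0 .
\]
The function $\Phi$ has limits at $\pm\infty$. If $\beta=\tau=1$ and $L=\infty$, then $W\in H^\infty(\R)$.
\end{lemma}

\begin{proof}
The function $\Theta=f-\H W$ is bounded in $L^2$. By \eqref{Theta}, $\|\Theta'\|_{[x]}\lesssim\jb x$, so $|\Theta|\lesssim\jb y^{1/2}$. Also by \eqref{Theta},
\begin{equation}\label{tail}
\big(\alpha^{-1}|y|^\alpha Z\big)'=|y|^\alpha\Theta'/y\quad(\alpha>0),\qquad(V+\beta\log|y|)'=\Theta'/y\quad(\alpha=0).
\end{equation}
Integrating by parts, we find that $Z$ is bounded, and that $\Phi$ has oscillation $O(r^{-1/4})$ on $y\geq r$ and on $y\le-r$. Together with local compactness, this gives the convergence of $\Phi_n$.

Lemma \ref{reg} now applies. With the identity $yW=f'-DW-Z$ on the left, it shows that $(W_n)$ is tight in $L^2$. Since $\H W=f-\Theta$, the sequence also converges in $L^2_{loc}$. For the last assertion, we differentiate the equation and apply Lemma \ref{ell} repeatedly.
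\end{proof}

\emph{In the rest of this section, $\alpha=0$ and $\ell=\infty$.} Since $\gamma(0)=1$ and $\gamma(\infty)=0$, we can fix $0<L_1<L_2$ such that
\[
\re\gamma>1/2\ \text{ on }[0,L_1],\qquad\re\gamma<1/2\ \text{ on }[L_2,\infty).
\]
We consider three families of parameters:
\begin{enumerate}
\item[(F1)] $\tau=1$ and $(L,\beta)=(\sigma_+,1+\sigma_-)$, with $-\infty<\sigma\le+\infty$;
\item[(F2)] $\beta=1$, $L_1\le L\le L_2$ and $0\le\tau\le1$;
\item[(F3)] $\tau=0$, $L=L_2$ and $\beta\ge1$.
\end{enumerate}
For a solution, we set
\[
w=V+\beta\log|y|,\qquad a=w(-\infty),\qquad\rho=yf,\qquad c_-=R^2=\tau e^a .
\]
Thus $w=a-q[f]$, $\Gamma[f]=\pi\beta-iJ$ and $\rho(-\infty)=-c_-$. The weight $h$ has been chosen so that $\rho$ is continuous at $0$ and
\begin{equation}\label{rho}
\rho'=f\Theta'\quad\text{on }(-\infty,L).
\end{equation}
We also write
\[
\Gamma_x=\Gamma[f\one_{y<x}],\qquad m=\int_0^\infty f\jb y^{-2}dy .
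\]
The potentials of $f_-=f\one_{y<0}$ and $f_+=f\one_{y>0}$ are denoted by $\Theta_\pm$, $q_\pm$, and so on. Note that $f\one_{y<x}$ is regular and that $f_+$ is of type (c).

\subsection{The flux identity and its consequences}

\begin{lemma}\label{flux}
For every finite $x\in[0,L]$,
\begin{equation}\label{star}
c_-+\rho(x)=\frac{|\Gamma_x|^2}{2\pi}+\mathcal C(x),\qquad\mathcal C(x)=\iint_{y<x<z}\kappa(y,z)f(y)f(z)\,dydz\ge0 .
\end{equation}
With $\rho(L)$ denoting the limit from the left, we have for all $L\le\infty$
\begin{gather}
c_-+\rho(L)=\frac{\pi^2\beta^2+J^2}{2\pi},\label{E}\\
|\Gamma_0|\lesssim R,\qquad m\lesssim\beta+J_+,\qquad\int_x^{x+1}f\lesssim(\beta+R)\jb x\quad(x\ge0).\label{mass}
\end{gather}
If $\tau=0$, then $\beta\lesssim1$. If $\beta=1$ and $0<L\le\infty$, then
\begin{equation}\label{wall}
a+J\le\log\rho(L)+\int_L^\infty\Big(\frac{\re\gamma}y+\frac J\pi\re\A\Big)dy .
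\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{rho} over $(-\infty,x)$ and split $f$ at $x$. Parts (i) and (ii) of Lemma \ref{quad} give \eqref{star}. Taking $x=L$ gives \eqref{E}. When $L=\infty$, we use that $\mathcal C(x)\to0$, which follows from \eqref{kappa} since $\rho$ is bounded.

It follows that $|\Gamma_0|^2\le2\pi c_-\le|\Gamma|^2$. Thus $\Gamma_+=\Gamma-\Gamma_0=\int f_+\gamma$ satisfies
\[
|\Gamma_+|^2\le2\re(\Gamma_+\overline\Gamma)\le2(\pi\beta+J_+)|\Gamma_+| .
\]
By Lemma \ref{fresnel} we have $m\simeq|\Gamma_+|$, which gives the bound on $m$. We also have $\int_0^1f\lesssim\re\Gamma_+\lesssim\beta+R$.

For $x\ge1$, integrate \eqref{star} over $E=(x,x+1/x)\cap(0,L)$. The lower bound in \eqref{kappa} gives
\[
x\Big(\int_Ef\Big)^2\lesssim R^2+x\int_Ef .
\]
Hence $\int_Ef\lesssim1+R$, and \eqref{mass} follows. If $\tau=0$, the same argument on $E=(0,1)\cap(0,L)$ gives $\int_Ef\int_E\rho\lesssim\int_E\rho$. So $\int_0^1f\lesssim1$, and therefore $\pi\beta=\int f\re\gamma\lesssim1$.

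Finally, for $y>L$, Lemma \ref{quad}(iii) gives $yw'=\Theta'\le\re\gamma+\frac J\pi y\re\A$. Integrating, we get \eqref{wall}.
\end{proof}

Since $\int_0^\infty\re\A=\pi/4$, the relations \eqref{E}--\eqref{wall} imply that
\begin{equation}\label{mbound}
m\le C\quad\text{if $\tau=\beta=1$ and $L$, $R$ are bounded away from $0$.}
\end{equation}

We next estimate the solution on the left half-line.

\begin{lemma}\label{left}
For all $x\in\R$,
\[
\|\Theta_-\|_{[x]}+\int_x^{x+1}f_-+\jb x\,\|q_-+J_-\one_{y>0}\|_{[x]}\lesssim R .
\]
Moreover, $\int_x^{x+1}|\rho|\lesssim R^2$ for large negative $x$.
\end{lemma}

\begin{proof}
By Lemma \ref{quad}(ii), $\Theta_+'\ge0$ for $y<0$. Let $\varphi$ be as in \eqref{w1} and nonincreasing on $y<0$. Then \eqref{rho} and \eqref{w1} give
\begin{equation}\label{leftineq}
-\frac12\int\varphi'\Theta_-^2+\int_{-\infty}^0|\varphi'||\rho|+\Q_{y\varphi}(q_-)\le R^2\varphi(-\infty).
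\end{equation}
In the rest of the proof we omit the subscript $-$. Let $\N=R+\sup_x\|\Theta\|_{[x]}$, which is finite. By \eqref{mass}, $|\beta[f_-]|+|J|\lesssim R$.

From \eqref{Ieq} we get
\begin{equation}\label{qN}
\|q+J\one_{y>0}\|_{[x]}\lesssim\N/\jb x
\end{equation}
for $|x|\ge2$. By Hardy's inequality, we also get $\|I\|_{L^2(-4,4)}\lesssim\N$, so that $q=I'$ is $O(\N)$ in $H^{-1}(-4,4)$. Testing $Dq=\Theta-f_-+\pi\beta[f_-]\delta_0$ against bump functions gives $\int_x^{x+1}f_-\lesssim\N$. Elliptic regularity then extends \eqref{qN} to all $x$.

It remains to prove that $\N\lesssim R$. For large positive $x$, Lemma \ref{ell} applied to the last equation in \eqref{qeq} gives $\|\Theta\|_{[x]}\lesssim\N/x$.

For large negative $x$, take $\varphi$ decreasing from $1$ to $0$ on $[x-1,x+2]$. Then $K_{y\varphi}$ vanishes unless $\min(y,z)\le x+2$, and
\[
|K_{y\varphi}|\lesssim|x|\,(1+|y-x|+|z-x|)^{-2}.
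\]
By \eqref{leftineq} and \eqref{qN},
\[
\|\Theta\|_{[x]}^2+\int_x^{x+1}|\rho|\lesssim R^2+R\N+\N^2|x|^{-1/2}.
\]

For the middle region, take $\varphi=\varphi_0(y/r)$. Here $\varphi_0$ is nonincreasing on $(-\infty,1]$, and it equals $1$ for $y\le-2$, $-y$ for $|y|\le1/2$, and $0$ for $y\ge2$. The kernel is $O((r+|y|+|z|)^{-2})$, and it vanishes if $y,z>2r$ or $y,z<-2r$. So $|\Q_{y\varphi}(q)|\lesssim R^2+\N^2r^{-3/2}$, and \eqref{leftineq} gives
\[
\int_{|y|<r/2}\Theta^2\lesssim rR^2+\int_r^{2r}\Theta^2+\N^2r^{-1/2}\lesssim rR^2+\N^2r^{-1/2}.
\]
Altogether, $\N^2\lesssim rR^2+R\N+\N^2r^{-1/2}$. We conclude by fixing $r$ large.
\end{proof}

\begin{lemma}\label{local}
For $r\ge1$ we have, on $[-r,r]$,
\begin{equation}\label{struct}
V=a+P_{f\one_{|y|<2r}}+S,\qquad\|S\|_{W^{1,\infty}(-r,r)}\lesssim_r\beta+R .
\end{equation}
Consider a sequence of solutions, and numbers $\N_n\gtrsim\beta_n+R_n$ such that $f_n/\N_n$ converges vaguely to $\mu$. An atom of $\mu$ at $y_0$ has mass $2\pi\lim\beta_n/\N_n$ if $y_0=0$, and $2\pi\lim1/\N_n$ otherwise.
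\end{lemma}

\begin{proof}
The sources in $[-2r,2r]$ are handled by Lemma \ref{quad}(iv). Those in $y>2r$ are handled by \eqref{farV} and \eqref{mass}. By Lemma \ref{left}, the potentials $V$ and $\Theta$ of the sources in $y<-2r$ are $O(R\log(2+|x|))$ in $L^2(x,x+1)$. They solve $DV=-\Theta$ and \eqref{Theta} on $y>-2r$, so elliptic regularity applies. This proves \eqref{struct}.

In each family, $h$ has at most one singular point $y_n$ tending to $y_0$, namely $0$ or $L_n$. If there is none, let $y_n=y_0$. Take $\psi=(y-y_n)\chi((y-y_0)/\epsilon)$, where $\chi$ is a bump function equal to $1$ near $0$. Computing $\int\psi fW$ first from $f=he^V$ and then from \eqref{struct}, we find
\[
\int\psi'f+(\beta-1)\int\frac{\psi f}y=\frac1{2\pi}\iint_{|y|,|z|<2r}\frac{\psi(y)-\psi(z)}{y-z}f(y)f(z)\,dydz-\int\psi fS' .
\]
Divide by $\N_n^2$, let $n\to\infty$, and then let $\epsilon\to0$.
\end{proof}

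\subsection{Upper bound on the amplitude}

\begin{proposition}\label{upper}
In the family {\rm(F1)}, $R$ and $\beta$ are bounded.
\end{proposition}

\begin{proof}
If $\beta>1$, then $L=0$, and \eqref{E} gives $\beta\lesssim R$. So it suffices to rule out a sequence with $R\to\infty$.

\emph{Step 1: the limit.} Let $f/R\to\mu$ and $\beta/R\to\tilde\beta$. We claim that $m=o(R)$. This is trivial if $L=0$, and it follows from \eqref{mbound} if $\liminf L>0$. If $0<L\to0$, then $\beta=1$, and $\mu$ has no atom by Lemma \ref{local}. The claim follows, and $\mu$ is supported in $(-\infty,0]$.

By Lemmas \ref{left} and \ref{local}, the functions $q_-/R$, $\Theta_-/R$ and $I_-/R$ converge in $L^2_{loc}$ to some $\tilde q$, $\tilde\Theta$ and $\tilde I$. The limits inherit the bounds of Lemma \ref{left}, and they satisfy
\begin{equation}\label{tilde}
D\tilde q=\tilde\Theta-\mu+\pi\tilde\beta\delta_0,\qquad\tilde\Theta=\tilde I-y\tilde q,\qquad\tilde I'=\tilde q .
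\end{equation}
Near $0$ we have
\begin{equation}\label{near0}
\tilde q=-P_{\mu|_{[-2,0]}}-\tilde\beta\log|y|+(\text{a Lipschitz function}).
\end{equation}
On compact subsets of $(-\infty,0)$, the function $R^2e^{-q}=|\rho|$ has integral $O(R)$, and $q_+=o(R)$ by \eqref{qplus}. Therefore
\[
\tilde q\ge0\quad\text{on }(-\infty,0).
\]
An atom of $\mu$ at $0$ would have mass $2\pi\tilde\beta>0$, and \eqref{near0} would force $\tilde q\to-\infty$ there. So $\mu(\{0\})=0$. By \eqref{Ieq}, $\tilde I$ is bounded near $-\infty$. It is nondecreasing there, so $\tilde q\in L^1(-\infty,0)$ and $\theta=\tilde I(-\infty)$ exists.

\emph{Step 2: $\theta\ge\sqrt2$.} We compare with the solution of the dispersionless problem. For $y<0$, let
\[
b=\sqrt{y^2+2R^2}-|y|,\qquad q_b=\log\frac{R^2}{|y|b},\qquad I_b=b-|y|q_b .
\]
Then $b'=b/(b+|y|)$, $I_b'=q_b$, and $b/2\le I_b\le b$. By convexity,
\[
|y|I_-'+I_--Dq_-=f=be^{q_b-q}\ge b(1+q_b-I_-'-q_+).
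\]
Multiplying by $b'$, we get
\[
\big(b(I_--I_b)\big)'\ge b'(Dq_--bq_+).
\]
Let $\eta$ be a fixed smooth nonincreasing function, equal to $1$ near $-\infty$ and to $0$ for $y\ge-1$. We have $|D(\eta b')|\lesssim\min(\jb y^{-1},Ry^{-2})$. Hence, by Lemma \ref{left} and \eqref{qplus},
\[
\int|\eta'|\,b\,(I_--I_b)\ge\int q_-D(\eta b')-\int\eta b'bq_+\ge-C(R\log R+Rm)=-o(R^2).
\]
Both $b/R$ and $I_b/R$ tend to $\sqrt2$ on $\supp\eta'$. Since $\eta$ is arbitrary, $\tilde I\ge\sqrt2$ on $(-\infty,-1)$, and so $\theta\ge\sqrt2$.

\emph{Step 3: $\tilde q\ge0$ on $(0,\infty)$.} On this half-line $\tilde q$ is smooth, and it is bounded near $+\infty$. Since $\mu$ lives on $y\le0$, \eqref{near0} gives $\tilde q(y)\ge\tilde q(-y)-Cy$ for small $y>0$. So $\liminf_{y\to0^+}\tilde q\ge0$.

Let $v=\tilde q+\epsilon y_+^{1/2}$ with $\epsilon>0$. Since $D(y_+^{1/2})=0$ for $y>0$, \eqref{tilde} gives
\[
Dv+yv-\int_{-\infty}^yv\ge\theta>0\qquad(y>0).
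\]
If $v$ took a negative value, it would attain its global minimum at some $y>0$. At that point $Dv\le0$ and $yv\le\int_{-\infty}^yv$, a contradiction. It remains to let $\epsilon\to0$.

\emph{Step 4: $\tilde q=0$ on $(-\infty,0)$.} Apply \eqref{leftineq} with $\varphi=r\varphi_1(y/r)$. Here $\varphi_1$ is nonincreasing, equal to $y_-$ for $y\ge-1$, and constant for $y\le-2$. In the limit we obtain
\[
\frac12\int|\varphi'|(\tilde\Theta^2-2)+\Q_{y\varphi}(\tilde q)\le0 .
\]
On $(-r,\infty)$ we have $(y\varphi)'''=2\delta_0$. So $K_{y\varphi}\ge0$ when $y,z>-r$, by \eqref{Kpsi}. Elsewhere $|K_{y\varphi}|\lesssim r(r+|y|+|z|)^{-2}$. Since $\tilde q\ge0$ on $\R$, it follows that
\[
\Q_{y\varphi}(\tilde q)\ge-C\int_{-\infty}^{-r}\tilde q\longrightarrow0\qquad(r\to\infty).
\]
On the other hand, $\tilde\Theta\ge\theta+|y|\tilde q\ge\sqrt2$ for $y<0$. Hence $\theta=\sqrt2$ and $\tilde q=0$ on $(-\infty,0)$. Since $\mu(\{0\})=0$, \eqref{near0} now implies that $\tilde\beta=0$, and that $\tilde q$ is bounded above near $0$.

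\emph{Step 5: contradiction.} Fix a small $x>0$. Let $\psi\ge0$ be compactly supported, of class $\mathcal C^{1,1}$, and equal to $(x-y)_+^2$ for $y\ge0$. From $f=he^V$ we get
\[
\int\psi fW=-\int\psi'f+\psi(L)f(L^-)+(\beta-1)\int\frac{\psi f}{|y|}\ge-CR .
\]
By \eqref{farV}, replacing $W$ with $W[f\one_{y<1}]$ changes the left side by $O(Rm)=o(R^2)$. Apply \eqref{w2} to $f\one_{y<1}$, divide by $R^2$ and pass to the limit. This gives
\[
\int\psi'\tilde\Theta\tilde q+\frac12\int(y\psi)'\tilde q^2+\Q_\psi(\tilde q)\ge0 .
\]
Here $\tilde q$ is supported in $[0,\infty)$, where $\psi'''=-2\delta_x$. So $\Q_\psi(\tilde q)\le0$, and
\[
2\int_0^x(x-y)\tilde\Theta\tilde q\le\frac12\int_0^x(x-y)^2\tilde q^2 .
\]
On $(0,x)$ we have $0\le\tilde q\le C$ and $\tilde\Theta\ge\sqrt2-Cx$. For small $x$ this forces $\tilde q=0$ on $(0,x)$. Since $\tilde q\ge0$ on $\R$, we then have $D\tilde q\le0$ on $(0,x)$. But \eqref{tilde} gives $D\tilde q=\sqrt2$ there.
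\end{proof}

\subsection{Estimate far to the right}

\begin{proposition}\label{right}
Consider solutions with $\tau=\beta=1$, $L\ge1$, and $R$ bounded above and away from $0$. There are $r_0$ and $C$, independent of the solution, such that $\rho\le C$ on $[r_0,L)$.
\end{proposition}

\begin{proof}
By \eqref{mbound} and \eqref{mass}, $m$ and $\Gamma$ are bounded. Let $c_+=e^{w(+\infty)}=c_-e^J$.

Let $\eta=\eta_0(y/r)$ increase from $0$ to $1$ on $[r,2r]$, and set $\zeta=\eta/y$. Then $\int\eta'w=\log c_+-\int\zeta\Theta'$. The polarized form of \eqref{rank} and Lemma \ref{smooth} give $\int\zeta\Theta'=-\int f\zeta'+O(r^{-2})$. Therefore
\begin{equation}\label{avg}
\int\eta'w=\log c_+-\int_r^\infty\frac f{y^2}+O\Big(\int_r^{2r}\frac f{y^2}+r^{-2}\Big).
\end{equation}
In particular, $w\le C$ at some point of each interval $[r,2r]$. Since $w'=\Theta'/y$, it is enough to prove that $\Theta'<1/4$ on $[r_1,L)$ for some uniform $r_1$.

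For each individual solution, this inequality holds near $L$. Indeed, if $L<\infty$, the jump of $f$ makes $\Theta'\to-\infty$ as $y\to L^-$. If $L=\infty$, then $\Theta'$ is uniformly locally in $L^2$ by Lemma \ref{reg}, and $(D+y)\Theta'=f\Theta'-\Theta$. So $\Theta'\to0$ by Lemma \ref{ell}.

Thus, if the claim fails, there is a sequence of solutions, and points $z\to\infty$ with $z<L$, such that
\[
\Theta'(z)=1/4,\qquad\Theta'<1/4\ \text{ on }(z,L).
\]
We may assume that $c_\pm$ and $J$ converge, and we denote their limits by the same letters.

\emph{Step 1: the far mass is small.} Since $m$ is bounded, we can choose $r\to\infty$ with $32r\le z$ and $\int_r^{2r}f/y^2\to0$. Let $n=\lim\int_r^\infty f/y^2$, and set
\[
\Xi(s)=c_-(1+e^s)-\frac{\pi^2+s^2}{2\pi}.
\]
By \eqref{avg}, some $x\in[r,2r]$ satisfies $\rho(x)\le c_-e^{J-n}+o(1)$. Moreover $\Gamma_x\to\pi-i(J-n)$. So \eqref{star} gives $\Xi(J-n)\ge0$. On the other hand, \eqref{E} and \eqref{wall} give $\Xi(J)\le0$.

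At a zero $s$ of $\Xi$ we have $c_-e^s\ge s/2$. This is trivial for $s\le0$, and for $s>0$ it follows from $\pi^2+s^2\ge2\pi s$. So $\Xi'(s)=c_-e^s-s/\pi>0$ at every zero. We conclude that
\[
n=0,\qquad\Xi(J)=0,\qquad J\le2c_+ .
\]
Now \eqref{star} shows that $\rho\ge c_+-o(1)$ on $[r,L)$. Also, \eqref{avg} provides a point of $[z/2,z]$ at which $\rho\le c_++o(1)$.

\emph{Step 2: comparison with a smooth source.} Let $x$ minimize $\rho(y)y^{-1/4}$ on $[z/16,z]$. By Step 1, $x\ge(1/2-o(1))z$ and $c_+-o(1)\le\rho(x)\le2c_+$. Set
\[
\rho_0(y)=\rho(x)(y/x)^{1/4},\qquad f_0=\eta\,\rho_0/y,
\]
where now $\eta=\eta_0(4y/x)$. Then $f\ge f_0$ on $(-\infty,z]$, and $\rho/\rho_0$ decreases on $[z,L)$. So there is a finite $x'\in[z,L]$ such that
\[
f=f_0+f_1+f_2-f_3,
\]
where $f_1,f_2,f_3\ge0$ are supported in $[x,x']$, $(-\infty,x]$ and $[x',\infty)$ respectively.

By Step 1, $\Gamma[f_2]=\Gamma+o(1)$. For $x\le y\le x'$, Lemma \ref{smooth} and parts (ii) and (iii) of Lemma \ref{quad} give
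\[
\Theta[f-f_1]'(y)\le f_0'(y)+\frac1\pi\re\big(\gamma(y)\overline\Gamma\big)+o(y^{-2})\le\Big(\frac J\pi-\frac34c_++o(1)\Big)\frac1{y^2}.
\]
Since $J\le2c_+$ and $2/\pi<3/4$, the right side is at most $-c_+/(10y^2)$.

If $f_1=0$, this contradicts $\Theta'(z)=1/4$. Otherwise, \eqref{rank} and Step 1 yield
\[
\int f_1\Theta'\le-\frac{c_+}{10}\int\frac{f_1}{y^2}+C\Big(\int\frac{f_1}{y^2}\Big)^2<0 .
\]
But on $[x,x']$, the function $v=\log(\rho/\rho_0)$ is nonnegative and vanishes at $x$. It satisfies
\[
f_1\Theta'=(\rho-\rho_0)w'=\big(\rho_0(e^v-1-v)\big)'+\frac{\rho_0v}{4y}.
\]
So $\int f_1\Theta'\ge0$, a contradiction.
\end{proof}

\subsection{The compactness alternative}

For a solution $V$, let $\nu=\max_{[0,L_2]}V$.

\begin{proposition}\label{alt}
In the family {\rm(F1)}, and whenever $\tau=0$, the quantity $a$ is bounded above. Consider any sequence of solutions in {\rm(F1)--(F3)} with $a$ bounded above. Along a subsequence, one of the following holds:
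\begin{enumerate}[(i)]
\item $\beta+\|\Phi\|_{L^\infty}+\|W\|_{L^2}$ is bounded;
\item $a\to-\infty$, $\nu\to+\infty$, and $L$ converges to a point of $(L_1,L_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (F1), the first assertion is Proposition \ref{upper}. For $\tau=0$, it follows from \eqref{mass} and \eqref{struct}. Along the sequence, $\beta$ and $R$ are therefore bounded. Let $f\to\mu$ vaguely and $L\to L_\infty$.

Suppose first that $\mu$ has an atom at $y_0$. Its mass is given by Lemma \ref{local}, so $|y|^{\beta-1}e^{P_\mu}$ is integrable on neither side of $y_0$. We apply Fatou's lemma to \eqref{struct}. If $y_0<0$, it gives $R\to0$, which contradicts Lemma \ref{left}. So $y_0\ge0$, and it gives $a\to-\infty$. Then $R\to0$, and the Brezis-Merle bound shows that $f\to0$ locally uniformly away from the atoms.

Let $x\in(0,L_\infty)$ be a point which is not an atom. By \eqref{star}, $\Gamma_x\to0$ and $\Gamma_0\to0$, so $\int_0^xf\re\gamma\to0$. Therefore $L_\infty$ is finite, and it is the only atom. It follows that $\pi\beta\to\mu(\{L_\infty\})\re\gamma(L_\infty)$. By Lemma \ref{local}, this is impossible if $L_\infty=0$, and otherwise it gives
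\[
\beta\to2\re\gamma(L_\infty).
\]
This excludes (F3). In the other families $\beta=1$, so $L_\infty\in(L_1,L_2)$, and (ii) holds.

Suppose now that $\mu$ has no atom. By the Brezis-Merle bound, $e^{-a}f$ is bounded in $L^2_{loc}$. So $V-a$ is bounded in $H^1_{loc}$. If $a\to-\infty$, then $\mu=0$ and $R\to0$, and \eqref{mass} gives $\re\Gamma\to0$. This contradicts $\re\Gamma\ge\pi$. Thus $a$ is bounded. Then $m$ is bounded, by \eqref{mass} or \eqref{mbound}, and $\Phi$ is bounded above on $(0,L)$, by Proposition \ref{right}.

For large negative $x$, Lemma \ref{left} gives $\int_x^{x+1}f\lesssim1/|x|$. On the left we also have
\[
Dq_-=\Theta_--f,\qquad f=R^2|y|^{-1}e^{-q_--q_+},\qquad q_+\ge0 .
\]
So the Brezis-Merle bound, elliptic regularity and \eqref{qplus} bound $q$ and $\|W\|_{[x]}$ there. For large positive $x$, Lemma \ref{ell} gives $\|W\|_{[x]}\lesssim(1+\sup_{x'}\|W\|_{[x']})/x$. Hence $\sup_x\|W\|_{[x]}$ is bounded. Lemma \ref{reg} now bounds $\|W\|_{L^2}$, and \eqref{tail} bounds $\Phi$, as in the proof of Lemma \ref{comp}.
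\end{proof}

\section{Proof of Theorem \ref{thprof}}

\emph{Setting.} Proposition \ref{alt} allows us to fix successively three constants, relative to the solutions in (F1)--(F3) with $\alpha=0$ and $\ell=\infty$.
\begin{itemize}
\item We choose $a_0$ such that $a<a_0-1$ in (F1) and whenever $\tau=0$.
\item We choose $N$ such that every solution with $a\le a_0$ and $\nu\ge N$ has $L\in(L_1,L_2)$ and $a<a_0$. One more largeness condition on $N$ is imposed in Step 2.
\item We choose $M$ such that $|\nu|+\|\Phi\|_{L^\infty}+\|W\|_{L^2}<M-1$ for every solution with $a\le a_0$ and $\nu\le N+1$.
\end{itemize}

Now let $\ell$ be finite. For $(\nu,v)\in\R\times\mathcal C([-\ell,\ell])$, set $V=\nu+v$ and define $f$ by \eqref{P}. Let $\mathcal Kf$ be the primitive of $W[f]$ whose maximum on $[0,L_2]$ is $0$. Problem \eqref{P} is equivalent to
\begin{equation}\label{LS}
Z[f](0)-\beta-\alpha V(0)=0,\qquad v-\mathcal Kf=0 .
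\end{equation}
By Lemma \ref{solv}(a), the left side is a compact perturbation of the identity, and it is continuous in all the parameters. We compute its Leray-Schauder degree on open subsets of the bounded open set
\[
\mathcal O=\{|\nu|<M,\ \|\Phi\|_{L^\infty(-\ell,\ell)}<M,\ \|W[f]\|_{L^2}<M\}.
\]
Each homotopy below is admissible for all large $\ell$, and in Step 3 for all small $\alpha$, uniformly. Indeed, boundary solutions with $\ell\to\infty$ and $\alpha\to0$ would converge, by Lemma \ref{comp}, to a solution excluded by the choice of $a_0$, $N$ and $M$. In this limit $\Phi(-\ell)\to a$.

\emph{Step 1.} Let $\alpha=0$ and $\tau=1$. Let $\Lambda(\nu)$ be equal to $L_2$ for $\nu\le N$, to $L_1$ for $\nu\ge N+1$, and affine in between. On $\mathcal O\cap\{\nu<N+1\}$, we use the parameters of (F1) with
\[
\sigma=\min(s,\Lambda(\nu)),\qquad-s_*\le s\le L_2 .
\]
There is no solution with $\nu=N+1$, since then $L\le L_1$. For $s_*$ large, Proposition \ref{upper} shows that there is no solution at $s=-s_*$. So the degree is $0$.

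At $s=L_2$ there is no solution with $\nu=N$. Therefore
\[
d_1+d_2=0 .
\]
Here $d_1$ is the degree on $\mathcal O\cap\{\nu<N\}$, where $L=L_2$. The number $d_2$ is the degree on $\mathcal O\cap\{N<\nu<N+1\}$, where $L=\Lambda(\nu)$.

\emph{Step 2: $d_2=\pm1$.} By excision, we may add the condition $\Phi(-\ell)<a_0$. We then decrease $\tau$ from $1$ to $0$, within (F2). For $\tau=0$, every solution with $N\le\nu\le N+1$ lies in our domain. So $d_2$ is the degree on the product of $(N,N+1)$ with a large ball.

Since $\mathcal Kf\le0$ on $[0,L_2]$, we may replace $v$ by $\min(v,0)$ in the definition of $f$. We also introduce an extra real unknown $\beta$. Up to sign, $d_2$ is then the degree of the system
\begin{equation}\label{three}
\beta-1=0,\qquad\beta-Z[f]=0,\qquad v-\mathcal Kf=0,
\end{equation}
where
\[
f=(y/L)^{(\beta-1)_+}\one_{0<y<L}\,e^{\nu+\min(v,0)},\qquad L=\Lambda(\nu).
\]
We claim that, if $N$ was chosen large enough, a solution of the last two equations has $\beta<1$ when $\nu=N$, and $\beta>1$ when $\nu=N+1$.

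Suppose that $L=L_2$ and $\beta\ge1$. Then $V-(\beta-1)\log L_2$ is a solution in (F3). So $\beta$ and $\nu$ are bounded by absolute constants, by Proposition \ref{alt}.

Suppose that $L=L_1$ and $\beta\le1$. Then $f=\one_{(0,L_1)}e^V$ and $\int f\re\gamma\le\pi$. So $\int f$ is at most a constant strictly smaller than $2\pi$. The proof of Lemma \ref{local} applies, with $h=\one_{(0,L_1)}$, and it shows that any atom of a limit of such functions has mass $2\pi$. Hence there is no atom, and the Brezis-Merle bound gives $\nu\le C$. This proves the claim.

Consequently, we may deform the first equation of \eqref{three} linearly into $\nu-N-1/2=0$. Since $0\le f\le e^{N+1}$, the map $(\beta,v)\mapsto(Z[f],\mathcal Kf)$ has bounded range, and we may deform it to $0$. So $d_2=\pm1$, and therefore $d_1\ne0$.

\emph{Step 3.} On $\mathcal O\cap\{\nu<N\}$, with $\tau=\beta=1$, we increase $L$ from $L_2$ to $\ell$, and then $\alpha$ from $0$ to a small $\alpha_0$ independent of $\ell$. The degree remains nonzero.

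Fix an integer $k\ge1/\alpha_0$ and let $\alpha=1/k$. For every large $\ell$, problem \eqref{P} has a solution in $\mathcal O$ with $L=\ell$. Letting $\ell\to\infty$, Lemma \ref{comp} yields $V$ with $V'\in H^\infty$ and
\[
(D+y)V'+1+\alpha V=\big((1+\alpha V)^{k+1}\big)' .
\]
Then $U=\alpha^\alpha(1+\alpha V)=\alpha^\alpha e^{\alpha\Phi}\jb y^{-\alpha}$ solves \eqref{prof}. The function $\Phi$ is bounded and has limits at $\pm\infty$. Finally, $\hat U=O(|\xi|^{\alpha-1})$ near $0$ by \eqref{ode}, so $U\in\dot H^s$ for $s>s_k$. \qed

\section{Proof of Theorem \ref{thblow}}

The profile $U$ is not in $L^2$. We shall cut off its tail and correct the data in finitely many directions.

Let $T=1/2$ and $\theta=-\log\lambda$. With $b=(k+1)U^k$, equation \eqref{foc} becomes
\[
\partial_\theta\eps=\mathcal L\eps+\mathcal R(\eps),\qquad\mathcal L\eps=-\frac1k\eps-y\eps'-D\eps'+(b\eps)',
\]
where $\mathcal R(\eps)=\big((U+\eps)^{k+1}-U^{k+1}-b\eps\big)'$. We have $b\in H^\infty$. By \eqref{prof}, $yb'$ tends to $0$ at infinity.

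Let $X_j=\dot H^{s_0}\cap\dot H^j$ for $j=2,3$. These spaces are algebras, they embed in $L^\infty$, they contain $U$, and $\mathcal C_0^\infty$ is dense in them. In particular,
\begin{equation}\label{Rest}
\|\mathcal R(\eps)\|_{X_2}\lesssim\|\eps\|_{X_3}^2\qquad\text{if }\|\eps\|_{X_3}\le1 .
\end{equation}

\emph{Step 1: energy estimates.} Along the linear flow,
\[
\frac d{d\theta}\|\eps^{(j)}\|_{L^2}^2=-2(j-s_k)\|\eps^{(j)}\|_{L^2}^2+(2j+1)\int b'(\eps^{(j)})^2+\text{l.o.t.}
\]
Here l.o.t.\ denotes terms bounded by $\|\eps\|_{X_j}\|\mathcal B\eps\|$, where $\mathcal B$ is a compact operator from $X_j$ to a Hilbert space. For $j=3$, the operator $\mathcal B$ is also bounded on $X_2$.

To remove the second term, let $v=\eps^{(j-1)}$. The contribution of $-D\eps'$ to $\frac d{d\theta}\int bvDv$ is
\[
\frac12\int b'(Dv)^2+\frac32\int b'(v')^2+\int b''vv'=2\int b'(v')^2+\text{l.o.t.},
\]
since the commutator of $\H$ with a function in $H^\infty$ is smoothing. For the same reason, the contribution of $(b\eps)'$ is of lower order. The scaling terms contribute $\int(yb'+Cb)vDv$, which is of lower order too. Therefore the corrected energy
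\[
E_j=\|\eps^{(j)}\|_{L^2}^2-\Big(j+\frac12\Big)\int b\,\eps^{(j-1)}D\eps^{(j-1)}
\]
satisfies $\frac d{d\theta}E_j=-2(j-s_k)\|\eps^{(j)}\|_{L^2}^2+\text{l.o.t.}$

For the nonlinear equation, the additional terms are $O(\|\eps\|_{X_3}^3)$ after the usual integration by parts. So, as long as $\|\eps\|_{X_3}$ is small,
\begin{equation}\label{E3}
\frac d{d\theta}E_3\le-E_3+C\|\eps\|_{X_2}^2,\qquad\|\eps\|_{X_3}^2\simeq E_3+C\|\eps\|_{X_2}^2 .
\end{equation}

\emph{Step 2: the linear flow.} The linear equation is well-posed in $X_2$. This follows from the energy method in the original variables. Along its flow,
\[
\frac d{d\theta}\|\eps\|_{\dot H^{s_0}}^2=-2(s_0-s_k)\|\eps\|_{\dot H^{s_0}}^2+2\langle(b\eps)',\eps\rangle_{\dot H^{s_0}},
\]
and $\eps\mapsto(b\eps)'$ is compact from $X_2$ to $\dot H^{s_0}$.

For $K$ large, $\|\eps\|_*^2=K\|\eps\|_{\dot H^{s_0}}^2+E_2$ defines an equivalent Hilbert norm on $X_2$. By Step 1, there are $c>0$ and a compact operator $\mathcal B$ such that
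\[
\langle\mathcal L\eps,\eps\rangle_*\le-c\|\eps\|_*^2+\|\mathcal B\eps\|^2 .
\]
Thus $\mathcal L$ is a compact perturbation of the generator of an exponentially decaying semigroup. It follows that $e^{\theta\mathcal L}$ is quasi-compact \cite[Section V.3]{EN}. Hence the spectral projection $\Pi$ of $\mathcal L$ on the closed right half-plane has finite rank, and for some $\eta\in(0,1/2)$,
\[
\|e^{\theta\mathcal L}(1-\Pi)\|_{X_2\to X_2}\lesssim e^{-2\eta\theta}.
\]
On the range of $\Pi$, we choose a Euclidean norm $|\cdot|$ for which $\langle\mathcal L\eps,\eps\rangle\ge-\frac\eta2|\eps|^2$.

\emph{Step 3: choice of the data.} By density, there are $e_i\in\mathcal C_0^\infty$ such that the $\Pi e_i$ form a basis of the range of $\Pi$. Given a small $\epsilon>0$, take $U_\epsilon\in\mathcal C_0^\infty$ with $\|U_\epsilon-U\|_{X_3}\le\epsilon$.

For each $\mathsf p$ in the range of $\Pi$ with $|\mathsf p|\le\epsilon$, there is a unique
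\[
u_0=U_\epsilon+\sum c_ie_i\in\mathcal C_0^\infty\qquad\text{such that }\Pi(u_0-U)=\mathsf p .
\]
It satisfies $\|u_0-U\|_{X_3}\lesssim\epsilon$. By the classical local theory \cite{ABFS}, the corresponding $H^\infty$ solution depends continuously on $\mathsf p$, and it exists as long as its $H^3$ norm stays bounded. Since the $L^2$ norm is conserved, it exists as long as $\theta$ is finite and $\|\eps\|_{X_3}$ is bounded.

Suppose that on some interval $[0,\theta_1]$ we have
\[
|\Pi\eps|\le\epsilon e^{-\eta\theta},\qquad\|\eps\|_{X_3}\le K_1\epsilon e^{-\eta\theta}.
\]
Duhamel's formula and \eqref{Rest} give $\|\eps\|_{X_2}\le C(\epsilon+K_1^2\epsilon^2)e^{-\eta\theta}$. Then \eqref{E3} gives the same bound in $X_3$. We fix $K_1$ large and then $\epsilon$ small. The second assumption is improved, so it holds as long as the first one does.

At a time when $|\Pi\eps|=\epsilon e^{-\eta\theta}$, we have
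\[
\frac d{d\theta}\big(e^{2\eta\theta}|\Pi\eps|^2\big)\ge\eta\epsilon^2-CK_1^2\epsilon^3>0 .
\]
Suppose that equality were reached in finite time for every $\mathsf p$. By this transversality, the first such time would depend continuously on $\mathsf p$. The value of $e^{\eta\theta}\Pi\eps$ at that time would then define a retraction of a finite-dimensional ball onto its boundary, which is impossible.

Hence, for some $\mathsf p$, we have $\|\eps\|_{X_3}\lesssim e^{-\eta\theta}=\lambda^\eta$ for all $\theta\ge0$. The blow-up rates follow by scaling. \qed

\end{document}
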